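\documentclass[12pt]{article}
\usepackage{a4wide,amsthm,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand\EE{{\mathbb E}}
\newcommand\PP{{\cal P}}
\newcommand\one{{\mathbf 1}}
\newcommand\eps{\varepsilon}
\newcommand\piu{\pi_{\mathrm u}}

\begin{document}
\title{Uniform Tur\'an density of large cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the 1980s, Erd\H os and S\'os proposed to study Tur\'an problems in hypergraphs with evenly spread edges.
A construction of R\"odl shows that the uniform Tur\'an density of the complete hypergraph $K_t^{(3)}$ is at least $(t-3)/(t-2)$.
Kielak, Kr\'al', Lamaison, Liu, Shu and Wu, and independently Buci\'c, recently proved that this bound is tight for the tetrahedron $K_4^{(3)}$.
No larger clique has been resolved.
We prove that the uniform Tur\'an density of $K_t^{(3)}$ equals $(t-3)/(t-2)$ for every sufficiently large $t$.
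The proof does not use a computer.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The Tur\'an density of the complete $3$-uniform hypergraph $K_t^{(3)}$ is unknown for every $t\ge4$.
The conjectured extremal hypergraphs have large independent sets, and Erd\H os and S\'os~\cite{ErdS82} proposed a variant of the problem that rules these out.
A $3$-uniform hypergraph on $n$ vertices is \emph{$(d,\eta)$-dense} if every vertex set $U$ spans at least $d\binom{|U|}{3}-\eta n^3$ edges.
The \emph{uniform Tur\'an density} $\piu(H)$ is the supremum of those $d$ for which there are arbitrarily large $H$-free $(d,\eta)$-dense hypergraphs for every $\eta>0$.

Glebov, Kr\'al' and Volec~\cite{GleKV16} and Reiher, R\"odl and Schacht~\cite{ReiRS18} showed that $\piu(K_4^{(3)-})=1/4$.
Lamaison~\cite{Lam24} reduced the computation of $\piu$ to a problem on finite objects called palettes, and Lamaison and Wu~\cite{LamW24} used this reduction to resolve large stars.
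For cliques, a construction of R\"odl~\cite{Rod86} gives
\begin{equation}
\piu(K_t^{(3)})\ge\frac{t-3}{t-2}.\label{eq:rodl}
\end{equation}
Whether equality holds for all $t\ge4$ is a question raised in Reiher's survey~\cite[Section 2]{Rei20}.
The case $t=4$ was settled in 2026 by Kielak, Kr\'al', Lamaison, Liu, Shu and Wu~\cite{KieKLLSW26} and by Buci\'c~\cite{Buc26}.
Both proofs rest on computer certificates specific to the tetrahedron.
To our knowledge, it has not even been known whether $1-\piu(K_t^{(3)})$ is asymptotic to $1/t$.

We extend the theorem of~\cite{KieKLLSW26,Buc26} from the tetrahedron to all but finitely many cliques.

\begin{theorem}[Uniform Tur\'an density of large cliques]
\label{thm:main}
There exists $t_0$ such that $\piu(K_t^{(3)})=\frac{t-3}{t-2}$ for every $t\ge t_0$.
\end{theorem}

The vertex--pair variant of the uniform Tur\'an density lies between the two sides of \eqref{eq:rodl}, see~\cite{Rei20}, so it is also determined for $t\ge t_0$.
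Our value of $t_0$ is enormous.
The cases $5\le t<t_0$ remain open, and our method does not recover the case $t=4$.

The proof builds on several known ideas.
As in~\cite{KieKLLSW26}, we start from Lamaison's theorem and symmetrize the palette.
Lemma~\ref{lm:local} is a local lemma in the spirit of Harris and Srinivasan~\cite{HarS19}, which we prove by a counting argument like those of Rosenfeld~\cite{Ros20} and Wanless and Wood~\cite{WanW22}.
Lemma~\ref{lm:nibble} is a weighted variant of theorems of Glock and Sudakov~\cite{GloS22} and Kang and Kelly~\cite{KanK22}, which extend work of Loh and Sudakov~\cite{LohS07}.
We also use mean-one reweighting as in Johansson's coloring method~\cite{Joh96}, the random ordering proof of the Caro--Wei bound (see~\cite{AloS16}), and Walkup's approach to matchings in sparse random graphs~\cite{Wal80}.
The main new ingredients are the removal of soft constraints in Section~\ref{sec:soft} and the exact construction in Section~\ref{sec:extremal}.

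\section{Palettes}
\label{sec:palette}

A \emph{palette} is a pair $\PP=(\Gamma,T)$, where $\Gamma$ is a finite set of \emph{colors} and $T\subseteq\Gamma^3$.
Its \emph{density} is $|T|/|\Gamma|^3$.
Triples in $T$ are \emph{feasible}, and triples in $B=\Gamma^3\setminus T$ are \emph{bad}.
Let $K_t$ be the complete graph on $[t]=\{1,\ldots,t\}$.
In a triangle $i<j<l$, we call $ij$, $il$ and $jl$ the \emph{left}, \emph{top} and \emph{right} edge.
A colored triangle is bad if its colors, read in this order, form a bad triple.
A coloring of the edges of $K_t$ is \emph{good} if it has no bad triangle.
We use the following case of the main result of~\cite{Lam24}.

\begin{theorem}[Lamaison]
\label{thm:palette}
The value $\piu(K_t^{(3)})$ is the supremum of the densities of the palettes that admit no good coloring of $K_t$.
\end{theorem}

R\"odl's palette has $t-2$ colors, and $xyz$ is bad when $x=y$.
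Two of the $t-1$ edges at the vertex $1$ must share a color, so no coloring is good. This proves \eqref{eq:rodl}.

Let $\mu$ be a probability distribution on $\Gamma$ with full support, and put $\eps=\mu^3(B)$.
The three \emph{degrees} of a color $x$ are the probabilities that a random triple is bad given that $x$ is its left, top or right color.
We say that $(\PP,\mu)$ is \emph{admissible} if $\eps<1/(t-2)$ and the degrees of each color sum to $3\eps$.
All degrees are then at most $4/t$, provided $t\ge8$.
The \emph{codegrees} are
\[w_1(x,y)=\mu\{z:xyz\in B\},\quad w_2(y,z)=\mu\{x:xyz\in B\},\quad w_3(x,z)=\mu\{y:xyz\in B\}.\]
Let $\bar w(x,y)$ be the largest of the six numbers $w_a(x,y)$ and $w_a(y,x)$.
For each $x$, the mean of $\bar w(x,\cdot)$ is at most $6\eps$.
Finally, put
\[h_a=t\cdot\EE\,w_a^2\qquad(a=1,2,3),\]
where the colors are chosen independently from $\mu$.
For adjacent edges $e$ and $f$ of $K_t$, let $R_{ef}$ be $h_1/t$, $h_2/t$ or $h_3/t$ according to whether they are the left and top, the top and right, or the left and right edges of their triangle.
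Set $R_{ef}=0$ for all other pairs.

\section{Proof overview}
\label{sec:overview}

We must find a good coloring for every admissible palette.
Each edge lies in $t-2$ triangles, so a random coloring puts it in fewer than one bad triangle on average.
The Lov\'asz Local Lemma falls short of this by a constant factor, and R\"odl's palette leaves no room for any loss.

A pair of colors with codegree $1$ is an outright conflict.
A pair with smaller codegree can be rescued by a suitable color on the third edge.
We call such constraints hard and soft, respectively.
In Section~\ref{sec:soft}, we show that soft constraints can be removed.
We give a bounded random list of colors to each edge and color a very sparse random set of edges.
A color in a long list is kept only if all its soft constraints have been rescued in this way.
Few colors survive, but they survive independently, so the density of the hard constraints does not grow.
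After boundedly many such steps, a graph problem remains, and we solve it by the semi-random method.
The outcome is that a good coloring exists whenever there are bounded positive weights $r$ with $Rr$ uniformly smaller than $r$.

We will see that $h_1+h_2+h_3\le1+o(1)$, and that such weights exist unless $h_1$ or $h_2$ is close to $1$.
By symmetry, it remains to treat $h_1\approx1$, which is the situation of R\"odl's palette.
This is done in Section~\ref{sec:extremal}.
Only the edges at the first few vertices are now critical.
We use the inequality $\eps<1/(t-2)$ to find $t-1$ colors that can appear together at one vertex, and we place them at each of the first $\alpha t$ vertices in a random order.
The remaining edges then have enough slack for Section~\ref{sec:soft} to apply.

\section{Preliminaries}
\label{sec:prelim}

We use two standard tools, see~\cite{AloS16}.
The first is the Local Lemma: events of probability at most $p$, each independent of all but $D\ge1$ others, can all be avoided if $4pD\le1$.
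The second is the bounded differences inequality: if changing the $i$-th of some independent variables changes $X$ by at most $c_i$, then $\Pr(|X-\EE X|\ge\lambda)\le2\exp(-2\lambda^2/\sum c_i^2)$.

Call a bad triple \emph{thick} if at least two of its three codegrees exceed $t^{-1/3}$.

\begin{lemma}
\label{lm:sym}
Every palette of density greater than $\frac{t-3}{t-2}$ has a restriction to a subset of colors that is admissible for some $\mu$.
In an admissible palette, the thick triples have measure $O(t^{-4/3})$, and $h_1+h_2+h_3\le1+O(t^{-1/3})$.
\end{lemma}

\begin{proof}
Choose $\mu$ minimizing $\mu^3(B)$ and restrict to its support.
The uniform distribution shows that $\eps<1/(t-2)$.
The sum of the degrees of $x$ is the partial derivative of $\mu^3(B)$ in $\mu(x)$.
By minimality, it does not depend on $x$, and its mean is $3\eps$.

Given a color and two positions, the colors having codegree above $t^{-1/3}$ with it have measure at most $4t^{-2/3}$.
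Hence the thick triples have measure at most $48t^{-4/3}$.
Finally, $h_1+h_2+h_3=t\,\EE[\one_B(w_1+w_2+w_3)]$, and $w_1+w_2+w_3\le1+2t^{-1/3}$ on bad triples that are not thick.
\end{proof}

Consider finitely many independent random variables with finite ranges.
A \emph{$k$-statistic} is a sum $X=\sum_jX_j$ of non-negative \emph{terms}, each determined by a specified set of at most $k$ variables.
Suppose that the conditional expectation of $X$, given any values of any $q$ or fewer variables, is at most $a$.
Let $Y\ge0$ be determined by at most $k$ variables.
Expanding $X^{\ell-1}$ and conditioning on the variables of each product gives, by induction on $\ell$,
\begin{equation}
\EE[YX^\ell]\le a^\ell\,\EE Y\qquad\mbox{whenever }k\ell\le q.\label{eq:moment}
\end{equation}

\begin{lemma}
\label{lm:local}
For all $k$ and $\theta\in(0,1]$ there is $\eta>0$, and for every $C$ there is $q$, such that the following holds.
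Consider finitely many $k$-statistics and finitely many events, where each event $A$ is determined by a non-empty set $U_A$ of variables. Suppose that
\begin{itemize}
\item[(a)] $\sum_{A:\,v\in U_A}2^{|U_A|}\Pr(A)\le\eta$ for every variable $v$,
\item[(b)] for every variable, the expectations of all terms using it, in all statistics, sum to at most $C$, and
\item[(c)] each statistic $X$ has conditional expectation at most $a_X\le1$ given any values of at most $q$ variables.
\end{itemize}
Then some outcome avoids all the events and satisfies $X\le a_X+\theta$ for all the statistics.
\end{lemma}

\begin{proof}
Choose $\beta\in(0,1]$ with $(1+\beta)^k\le1+\theta/4$, and put $\eta=\beta/4$ and $\rho=\frac{1+\theta/4}{1+\theta/2}$.
Choose $\ell$ with $\rho^\ell\le1/2$ and $8C\rho^\ell/\theta\le\beta/4$, and put $q=k\ell$.
Let $b_X=a_X+\theta/2$.
Let $\psi_X$ be $1$ up to $b_X$, be $0$ from $a_X+\theta$ on, and be linear in between.
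For a set $V$ of variables, let $X^V$ be the sum of the terms of $X$ whose variables all lie in $V$.
For a set $I$ of statistics, define
\[\Phi(V,I)=\one[\mbox{no $A$ with $U_A\subseteq V$ occurs}]\prod_{X\in I}\psi_X(X^V)\qquad\mbox{and}\qquad\phi(V,I)=\EE\,\Phi(V,I).\]
We prove by induction on $|V|+|I|$ that
\[\phi(V,I-X)\le2\phi(V,I)\qquad\mbox{and}\qquad\phi(V-v,I)\le(1+\beta)\phi(V,I)\]
for $X\in I$ and $v\in V$.
Since $\phi(\emptyset,\emptyset)=1$, this shows that $\phi$ is always positive, as required.

Let $(V',I')$ be a smaller pair, and let $Y\ge0$ be determined by a set $U$ of variables.
Since $\Phi$ decreases in its first argument, independence and induction give
\[\EE[Y\Phi(V',I')]\le\EE Y\cdot\phi(V'\setminus U,I')\le(1+\beta)^{|U|}\,\EE Y\cdot\phi(V',I').\]
If $|U|\le k$, then expanding $X^\ell$ and using \eqref{eq:moment} yields
\[\EE[Y(X/b_X)^\ell\,\Phi(V',I')]\le(1+\beta)^{|U|}\rho^\ell\,\EE Y\cdot\phi(V',I').\]
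As $1-\psi_X(X^V)\le(X/b_X)^\ell$, the case $Y=1$ proves the first inequality.
For the second, note that $\Phi(V-v,I)-\Phi(V,I)$ is at most
\[\sum_{A:\,v\in U_A}\one_A\Phi(V-v,I)+\frac2\theta\sum_{X\in I}\;\sum_{X_j\text{ uses }v}X_j(X/b_X)^\ell\,\Phi(V-v,I-X).\]
The expectation of this is at most $(\eta+8C\rho^\ell/\theta)\phi(V-v,I)\le\frac{\beta}{1+\beta}\phi(V-v,I)$.
\end{proof}

\begin{lemma}
\label{lm:nibble}
Let $\delta\in(0,1/2]$ and $K\ge1$, and let $n$ be sufficiently large.
Consider a multipartite graph with at most one edge between any two parts.
Suppose that each part $V_e$ has a rate $r_e\in[1,3]$ and a probability distribution $p$ with values in $[1/n,2/n]$. Put
\[d(u)=\sum_f\sum_{v\in V_f,\,v\sim u}r_fp(v)\qquad\mbox{and}\qquad d_e=\sum_{u\in V_e}p(u)d(u).\]
If $d(u)\le K$ for all $u$ and $d_e\le r_e-\delta$ for all $e$, then some independent set meets every part.
\end{lemma}

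\begin{proof}
Let $\eta\le1$ be given by Lemma~\ref{lm:local} for $k=\theta=1$.
If $d(u)\le\eta/4$ for all $u$, we pick a random vertex in each part and apply that lemma to the events that both ends of an edge are picked.
We reach this state in a bounded number of rounds.

Let $\xi>0$ be small. The constants in $O(\xi^2)$ below depend only on $K$.
In one round, each part $f$ becomes active with probability $\xi r_f$ and then picks a vertex according to $p$.
A vertex dies if it has a picked neighbor.
Every picked vertex that survives joins the independent set, and its part is discarded.
In the other parts, we delete the dead vertices and renormalize $p$.

A vertex $u$ survives with probability $1-\xi d(u)+O(\xi^2)$.
The vertices of one part survive independently, as their neighbors lie in distinct parts.
Also $\sum p(u)d(u)^2\ge d_e^2$ and $1-\xi r_f\le(1-\xi\delta)(1-\xi d_f)$.
So each of the following fails with probability $e^{-\Omega(n)}$:
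\begin{gather*}
\sum_{u\in V_e\text{ survives}}p(u)=1-\xi d_e+O(\xi^2),\qquad\sum_{u\in V_e\text{ survives}}p(u)d(u)\le d_e(1-\xi d_e)+O(\xi^2),\\
\sum_{f\text{ inactive}}\;\sum_{v\in V_f,\,v\sim u}\frac{r_fp(v)}{1-\xi d_f}\le(1-\xi\delta)d(u)+O(\xi^2).
\end{gather*}
To control active parts that are not discarded, let $Y_u$ be the sum, over the neighbors $v$ of $u$, of $p(v)$ times the number of edges that meet the part of $v$ and have both ends picked.
This is a $2$-statistic with mean $O(\xi^2)$.
Conditioning on the choices of $q$ parts raises its mean by $O(q^2/n)$.
By \eqref{eq:moment} with $q=\lfloor n^{1/3}\rfloor$, we have $Y_u=O(\xi^2)$ except with probability $\exp(-\Omega(n^{1/3}))$.

Each part is adjacent to at most $Kn^2$ others, so the Local Lemma makes all these estimates hold together.
The new values then satisfy
\[d'(u)\le(1-\xi\delta)d(u)+O(\xi^2)\qquad\mbox{and}\qquad d'_e\le(1-\xi\delta)d_e+O(\xi^2).\]
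Choose $\xi$ so that the error terms are at most $\xi\delta\eta/8$.
The assumed bounds on $d(u)$ and $d_e$ persist, and $\max d(u)-\eta/8$ shrinks by a factor of $1-\xi\delta$.
The values of $p$ at most double in each round, so they stay between $1/n$ and $O(1/n)$ throughout.
\end{proof}

\section{Removing soft constraints}
\label{sec:soft}

Throughout this section, the palette is admissible and each edge $e$ of $K_t$ has a rate $r_e\in[1,3]$.

A \emph{system} consists of some edges of $K_t$, called \emph{parts}, and a family of constraints.
Each part $e$ has a finite set $V_e$ of \emph{candidates}, with positive weights $p$ summing to one.
A \emph{constraint} $(u,v,Z)$ lives in a triangle of $K_t$.
Its \emph{ends} $u$ and $v$ are candidates of two edges of the triangle, and $Z$ is a non-empty set of candidates of the third edge, its \emph{target}.
It forbids the triples $\{u,v,z\}$ with $z\in Z$, and its \emph{weight} is $p(u)p(v)p(Z)$.
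It is \emph{hard} if $Z$ contains all candidates of the target.
Distinct constraints forbid disjoint sets of triples.
A \emph{solution} chooses one candidate in each part and contains no forbidden triple.
A \emph{refinement} is a system whose solutions yield solutions of the original one.

Each constraint is declared \emph{main} or \emph{minor}, and distinct main constraints have distinct pairs of ends.
Some parts with a single candidate may be declared \emph{fixed}.
Constraints containing a fixed part are always minor, and no constraint contains three fixed parts.
Some triangles of $K_t$ are declared \emph{exceptional}.
For a part $e$ that is not fixed, we define:
\begin{itemize}
\item $S_e$ and $F_e$, the total weights of the main and of the minor constraints containing $e$;
\item $S^*_e$, the contribution of the exceptional triangles to $S_e$;
\item $H_e=\sum r_fp(u)p(v)p(Z)^2$, summed over the main constraints with one end $u$ in $e$, where $f$ is the part of the other end $v$.
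\end{itemize}
We call $S_e$, $S_e^*$ and $H_e$ the \emph{loads} of $e$. Note that $H_e\le3S_e$.
For a candidate $u$, let $p(u)s(u)$ be the total weight of the triples that contain $u$ and are forbidden by main constraints.
Thus $S_e=\sum_{u\in V_e}p(u)s(u)$.

A system is \emph{sparse} if the incidence graph between parts and main constraints has no $4$-cycle, and has no cycle of length at most $16$ through an edge joining a constraint to its target.
In particular, each triangle then carries at most one main constraint.

A partial coloring of $K_t$ without bad triangles defines an \emph{initial system}.
Colored edges are fixed parts, and every other edge has the candidates $\Gamma$ with weights $\mu$.
Bad triples that are thick or lie in a triangle with a fixed part become minor constraints.
Any other bad triple has at most one pair with codegree above $t^{-1/3}$.
We take this pair (or any pair, if there is none) as its ends, and merge triples with the same ends into one main constraint.
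In this system,
\begin{equation}
S_e\le1,\qquad s(u)\le4\qquad\mbox{and}\qquad H_e\le\sum_{f\text{ not fixed}}R_{ef}r_f.\label{eq:initial}
\end{equation}

\subsection{Sampling}

\begin{lemma}
\label{lm:sample}
For every $\theta\in(0,1)$ there are $K$ and $n_0$, and for every $N\ge n_0$ there is $\tau>0$, such that the following holds for large $t$.
Consider a system with $S_e\le2$ and $F_e\le\tau$ for all $e$.
Suppose that it is initial, or that it is sparse and all candidates outside fixed parts have weight at most $\tau$.
Let integers $n_e\in[n_0,N]$ be given.
Then the system has a sparse refinement with no fixed parts and no minor constraints in which the weights in $V_e$ lie in $[1/n_e,2/n_e]$, all $s(u)$ are at most $K$, and each load has grown by at most $\theta$.
\end{lemma}

\begin{proof}
Put $\theta'=\theta/500$ and $K=6/\theta'$.
To \emph{trim} a system with $S_e\le3$, delete the candidates with $s(u)>3/\theta'$ and renormalize.
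Each part loses weight at most $\theta'$.
So the loads grow by at most $\theta/10$, and afterwards $s(u)\le K$.
Trimming does not change an initial system.

We trim, then sample, and then trim again.
To sample, take $n_e$ independent samples from $p$ in each part $e$ that is not fixed.
Regard them as distinct candidates of weight $1/n_e$ that inherit the constraints.
We apply Lemma~\ref{lm:local} to the samples, with the new loads divided by $10$ as $4$-statistics and with error $\theta/100$.
The terms using a given sample in a part $g$ have total expectation $O(S_g)$, so (b) holds with an absolute constant.

To check (c), fix at most $q$ samples and let $\nu$ give them their new weights.
The total mass of $\nu$ is at most $q/n_0$.
The new weight of a set $Z$ has conditional mean at most $(p+\nu)(Z)$, and its square has conditional mean at most $p(Z)^2+3\nu(Z)+p(Z)/n_0$.
Substitute these bounds into a load of $e$ and expand.
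The products without $\nu$ give at most the old load plus $O(1/n_0)$.
Those using $\nu$ only on $e$ give $O(Kq/n_0)$.
The others give $O(q/n_0)$, since every other part lies in at most one triangle with $e$.
So the loads grow by at most $\theta/2$ if $n_0$ is large.

We forbid each event that samples and fixed candidates form a triple forbidden by a minor constraint.
This contributes $O(N^2\tau)$ to (a), and it allows us to discard the fixed parts.
If the system is sparse, we also forbid two samples in one part to coincide.
This contributes $O(N\tau)$ and preserves sparseness.

If the system is initial, we forbid the configurations that violate sparseness.
Each consists of at most eight triples of samples forbidden by main constraints.
We claim that a configuration spanning $b$ vertices of $K_t$ has probability $O(t^{2-b-1/3})$.
A sample lies in $O(t^{b-2})$ potential such configurations, so they contribute $O(t^{-1/3})$ to (a).

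A $4$-cycle gives two triples in the same triangle with different pairs of ends.
If they share two samples, then for one of the triples the shared pair includes the target, and so has codegree at most $t^{-1/3}$.
If they share at most one sample, we use the degree bound.
In both cases the probability is $O(t^{-4/3})$.

If there is no $4$-cycle, take a shortest cycle that joins a constraint $c_1$ to its target $g$, and let $c_1,\ldots,c_\ell$ be its constraints in order.
The cycle uses $g$ and one more part of $c_1$.
By minimality, the remaining part of $c_1$ lies in none of $c_2,\ldots,c_\ell$.
Expose the triples of $c_2,\ldots,c_\ell$ in turn; their triangles cover all $b$ vertices.
The first triple, and each triple that adds a vertex, contains two unexposed samples and costs a factor of $4/t$.
Then expose the triple of $c_1$.
Its sample in the remaining part is new, and its other two samples include the one in $g$, so it costs a factor of $t^{-1/3}$.
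This proves the claim.
\end{proof}

\subsection{The removal step}

Suppose that every part is either \emph{small}, with weights in $[1/n,2/n]$, or \emph{big}, with weights in $[1/N,2/N]$.
A constraint is \emph{removable} if it is not hard, one of its ends is in a big part, and its other two parts are small.

\begin{lemma}
\label{lm:remove}
Let $K$, $\theta$ and $n$ be given, and let $N$ be sufficiently large.
Consider a sparse system as above with no fixed parts and no minor constraints, and with $S_e\le2$ and $s(u)\le K$.
By deleting candidates, reweighting and fixing some parts, we can obtain a sparse refinement in which no removable constraint survives, each load has grown by at most $\theta$, all candidates outside fixed parts have weight at most $2/n$, and $F_e\le3/n$.
\end{lemma}

\begin{proof}
Asymptotic notation in this proof refers to $N\to\infty$.
Put $\zeta=N^{-1/(400Kn^2)}$.
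Call a constraint \emph{heavy} if both its ends are in small parts and $p(Z)\ge\zeta$, and \emph{light} otherwise.
Each part lies in at most $D=2n^2/\zeta$ heavy constraints.
The \emph{ball} of a part consists of the parts reachable from it through at most two heavy constraints.
It contains at most $6D^2$ other parts.

Activate each small part independently with probability $\xi=1/(12D^2)$, and let it pick a uniformly random candidate.
An active part is fixed to its pick if no other part in its ball is active.
For a removable constraint $c=(u,v,Z)$, let $A_c$ be the event that its target is fixed to a candidate outside $Z$.
Then $\Pr(A_c)\ge\xi/(2n)$.
For a candidate $y$ of a big part, define
\[W(y)=\prod_c\frac{\one[A_c]}{\Pr(A_c)},\]
where $c$ runs over the removable constraints with end $y$.
There are at most $Kn^2$ factors, so $W(y)\le M:=N^{0.01}$.
Let $\tilde p=pW$ on big parts and $\tilde p=p$ on small parts.
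In each big part, we delete the candidates with $W=0$ and use the normalization of $\tilde p$ as the new weights.
This destroys all removable constraints.

Consider a part $e$.
Call a constraint \emph{relevant} if it contains $e$ and is not removable.
Let $Y$ consist of the candidates of big parts that lie in $V_e$ or occur in a relevant constraint.
Consider the removable constraints with an end in $Y$.
The balls of their targets are pairwise disjoint and contain no part of a relevant constraint.
Otherwise there would be a closed walk through at most eight constraints that passes from one of these removable constraints to its target exactly once, contradicting sparseness.
Hence the variables $W(y)$, $y\in Y$, have mean one.
Moreover, they are independent of each other and of the activation of the parts in relevant constraints.

Evaluate a load of $e$ using $\tilde p$ and only the relevant constraints.
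Its mean is at most the old load plus $O(M/N)$, where the error comes from the variance of $\tilde p(Z)$.
Changing $W(y)$ changes it by $O(M^4)$ times the old weight of the relevant forbidden triples through $y$.
These weights are $O(1/N)$ each and sum to $O(1)$.
So the load exceeds its old value by $o(1)$, except with probability $\exp(-N^{\Omega(1)})$.
With the same exceptional probability, $\tilde p(V_e)\ge1-N^{-0.1}$, and $\tilde p(Z)\le p(Z)+N^{-0.1}$ in every relevant constraint.

Given these estimates, every light relevant constraint has $\tilde p$-weight at most $2\zeta$.
Distinct relevant constraints share no part other than $e$.
Condition on the values $W(y)$, and consider the light relevant constraints with an active part other than $e$.
Their total $\tilde p$-weight has mean $O(\xi)$, and it is at most $\zeta^{1/3}$ except with probability $\exp(-\Omega(\zeta^{-1/3}))$.

Each part lies in at most $2N^3$ constraints, and all these events are determined within a bounded distance of $e$.
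By the Local Lemma, the estimates hold for all parts at once.
This gives the bounds on loads and weights.

It remains to bound $F_e$ when $e$ is not fixed.
Fixing and normalizing multiply the weight of a constraint by at most $2n^2$, so light constraints contribute $o(1)$.
No ball of a fixed part contains another fixed part.
So at most one heavy constraint at $e$ contains a fixed part, and it contains only one.
One of its ends is then in a small part that is not fixed, so its weight is at most $2/n$.
Finally, constraints with three small parts are heavy, so no constraint has three fixed parts.
\end{proof}

\subsection{Extending partial colorings}

\begin{lemma}
\label{lm:extend}
For every $\delta\in(0,1/2]$ there is $\tau>0$ such that the following holds for large $t$ and every admissible palette.
Suppose that some edges of $K_t$ are precolored without a bad triangle, and call the other edges free.
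Suppose that every free edge $e$ satisfies the following:
\begin{itemize}
\item $\sum_{f\text{ free}}R_{ef}r_f\le r_e-\delta$, and
\item if the free edges are colored independently according to $\mu$, then the expected number of bad triangles containing $e$ and a precolored edge is at most $\tau$.
\end{itemize}
Then the precoloring extends to a good coloring.
\end{lemma}

\begin{proof}
We choose the constants starting from the last step.
Let $K_*$ be given by Lemma~\ref{lm:sample} for the error $\delta/4$.
Let $n_*$ be large enough for that lemma and for Lemma~\ref{lm:nibble} with parameters $\delta/2$ and $3K_*$.
Let $\tau_*\le1$ be the value of $\tau$ in Lemma~\ref{lm:sample} for $N=n_*$.
Put $L=\lceil64/\tau_*\rceil$ and $\theta=\min\{\delta,\tau_*\}/(8L)$.
Let $K$, $n_0$ and $\tau(N)$ be given by Lemma~\ref{lm:sample} for $\theta$.
Choose $n_L,N_L,n_{L-1},\ldots,n_1,N_1\ge n_0$ in this order so that $3/n_L\le\tau_*/2$, the number $N_a$ satisfies Lemma~\ref{lm:remove} for $n_a$, and $3/n_{a-1}\le\tau(N_a)$.
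Set $\tau=\tau(N_1)/2$.

Split the edges of $K_t$ into $L$ classes, and call a triangle exceptional if two of its edges are in the same class.
A random splitting shows that we can have each edge in at most $4t/L$ exceptional triangles.
The initial system satisfies \eqref{eq:initial} and $S_e^*\le\tau_*/4$.
It also satisfies $F_e\le\tau(N_1)$ by Lemma~\ref{lm:sym}.

For $a=1,\ldots,L$, apply Lemma~\ref{lm:sample} with size $N_a$ for the parts of class $a$ and size $n_a$ for the others, and then apply Lemma~\ref{lm:remove}.
Each load grows by at most $2L\theta$ in total.
Hard constraints stay hard under these operations.
A constraint in a non-exceptional triangle is hard or removable at the step given by the class of one of its ends.
So at the end, every main constraint is hard or lies in an exceptional triangle.

Declare the main constraints in exceptional triangles minor; then $F_e\le\tau_*$.
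Apply Lemma~\ref{lm:sample} once more, with size $n_*$ and error $\delta/4$.
All remaining constraints are hard, and $H_e\le r_e-\delta/2$.
Join the two ends of each constraint by an edge.
The resulting graph satisfies the assumptions of Lemma~\ref{lm:nibble}, with $d_e=H_e$ and $d(u)\le3K_*$.
An independent set meeting every part is a solution, and it yields the desired coloring.
\end{proof}

\section{Nearly extremal palettes}
\label{sec:extremal}

We now treat admissible palettes with $h_1$ close to $1$, and we write $w=w_1$.

\subsection{Templates}

Let $\kappa\in(0,1/2]$.
A \emph{template} has $t-1$ \emph{symbols}, divided into groups $G_1,G_2,\ldots$.
Each symbol has a color, and we identify the two when evaluating $w$ or testing a triple.
An ordered pair $(x,y)$ of distinct symbols is \emph{allowed} if the group of $x$ does not come after the group of $y$.
An allowed pair is \emph{special} if $w(x,y)>\kappa$, and then its two symbols are also called special.
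Each special pair $(x,y)$ must have its own \emph{witness} $z$, which has a color such that $xyz$ is feasible.
We say that $z$ \emph{belongs} to $x$ and $y$.

A \emph{clash} is a bad triple $xyz$ in which $(x,y)$ is allowed and $z$ is a third symbol or a witness.
A collection of symbols and witnesses \emph{involves} its symbols and the symbols to which its witnesses belong.

\begin{lemma}
\label{lm:template}
There are absolute constants $c>0$ and $K$ with the following property.
For every $\kappa$ there is $K'$, and for every $\theta>0$ there is $\delta>0$, such that for large $t$ every admissible palette with $h_1\ge1-\delta$ has a template satisfying the following.
\begin{itemize}
\item[(T1)] Each group has at least $ct$ symbols.
\item[(T2)] The sum of $w$ over the allowed pairs containing a given symbol is at most $K$. The sum over all allowed pairs is at most $\theta t$.
\item[(T3)] Each symbol is involved in at most $K't$ clashes. At most $\theta t^2$ clashes consist of three symbols.
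\item[(T4)] Each witness $z$ has $\sum_{z'\ne z}\bar w(z,z')\le K'$, summed over witnesses $z'$, and lies in at most $K't$ bad triples of distinct witnesses.
\item[(T5)] Two distinct witnesses belonging to a common symbol have $\bar w\le t^{-1/2}$. Three distinct witnesses involving only three symbols never form a bad triple.
\end{itemize}
\end{lemma}

\begin{proof}
Define $\gamma$ by $\EE[w(1-w)]=\gamma\eps$.
Then $\EE w^2=(1-\gamma)\eps$, so $\gamma\le2\delta$ and $t-2<1/\eps\le2t$.
We build a random set of expected size greater than $t-2$, with a surplus that pays for all the deletions we need.

\smallskip\noindent\emph{The random set.}
Take a Poisson process on $\Gamma\times(0,\infty)$ with intensity $\eps^{-1}\mu\otimes ds$, and call the second coordinate time.
For each ordered pair of distinct points, independently add an arc from $x$ to $y$ with probability $w(x,y)^2$.
For a color $x$, let $d^+$, $d^-$ and $d^\cup$ be the rates per unit time of out-neighbors, in-neighbors, and neighbors of either kind.
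Put $d=(d^++d^-)/2$ and $b=d^\cup-d$.
Then $0\le b\le d\le3/2$ and $\EE d=1-\gamma$.
The rate of points joined to $x$ by exactly one arc is $2b$.

Let $\rho=\max\{0,\frac12-\min\{d^+,d^-\}\}$.
A point at time $s$ passes an independent test with probability $e^{-\rho s}$.
A point that passes is \emph{kept on the left} if it sends no arc to an earlier point.
Otherwise, it is \emph{kept on the right} if it receives no arc from an earlier point.
The probability of being kept, integrated over time, is
\[\frac1{d^++\rho}+\frac1{d^-+\rho}-\frac1{d^\cup+\rho}\;\ge\;2-d+\frac b9.\]
Indeed, if $\rho>0$, the left side is at least $2$.
If $\rho=0$, it is at least $\frac2d-\frac1{d+b}=\frac1d+\frac b{d(d+b)}$.
So the expected number of kept points is at least
\begin{equation}
\eps^{-1}(1+\gamma+\EE b/9).\label{eq:kept}
\end{equation}

Given $k$ points at times $s_1,\ldots,s_k$ and the arcs among them, the probability that all are kept is at most $\min_i2e^{-s_i/2}\le2\prod_ie^{-s_i/(2k)}$.
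We use the Mecke formula~\cite{LasP17}, which computes the expected sum over $k$-tuples of distinct Poisson points by adding $k$ points and integrating against the intensity.
For every function $f\ge0$ of $k$ points and the random choices made among them, it gives
\begin{equation}
\EE\sum_{\text{kept $k$-tuples}}f\le2(2k/\eps)^k\,\EE f.\label{eq:mecke}
\end{equation}
On the right, the colors are independent with law $\mu$, and the times are independent and exponential with mean $2k$.

\smallskip\noindent\emph{Classes.}
Split time into $2000$ intervals that are equally likely under the exponential law with mean $4$.
List $4000$ classes: first the points kept on the left, by decreasing time interval, and then those kept on the right, by increasing time interval.
No arc goes from a class to a later class.
Two kept points are never joined by both arcs.
Let $N$ be the number of kept points joined to another kept point.
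By \eqref{eq:mecke}, we have $\EE N\le64\,\EE b/\eps$, and the expected number of arcs inside classes is at most $64\,\EE b/(2000\eps)$.
Delete one end of each arc inside a class.

\smallskip\noindent\emph{Defects.}
For now, call every ordered pair of distinct kept points without an arc allowed.
For each such pair with $w>\kappa$, choose a witness from $\mu$ conditioned on feasibility.
This is possible, as pairs with $w=1$ always have an arc.

\emph{Defects of the first kind} are allowed pairs, with cost $w$, and clashes of three points, with cost $1/t$.
Let $\Sigma$ be their total cost.
Since $\EE[w(1-w^2)]\le2\gamma\eps$, we get $\EE\Sigma=O(\gamma t)$ from \eqref{eq:mecke}.
Also $\EE\Sigma^2=O(\gamma^2t^2+\gamma t)$.
Here disjoint defects give the first term.
The defects overlapping a given one contribute a factor of $O(1)$, since each new point costs a factor of $O(t)$ and all degrees are $O(1/t)$.
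These constants are absolute.

\emph{Defects of the second kind} are clashes with a witness (cost $1/t$), pairs of witnesses (cost $\bar w$), and bad triples of distinct witnesses (cost $1/t$).
The constants in their estimates depend on $\kappa$.
Given the colors of a pair, the probability that it has a witness of color $z$ is at most
\[\one[w>\kappa]\,(1-w^2)\,\frac{\mu(z)}{1-w}\le2\mu(z)\,\one[w>\kappa].\]
Each color has $w>\kappa$ with a set of measure $O(1/t)$.
Thus, in \eqref{eq:mecke}, each additional witness counts as a $\mu$-random color with multiplicity $O(t)$.
The multiplicity is $O(1)$ if the witness belongs to a point already counted.
The expected number of special pairs is $O(t^2\,\EE[w(1-w)])=O(\gamma t)$.
It follows that each of the three types has expected total cost $O(\gamma t)$.
It also follows that the expected numbers of pairs and of triples violating (T5) are $O(\gamma\sqrt t)$ and $O(\gamma)$.

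\smallskip\noindent\emph{Deletions.}
Delete every point involved in defects of the first kind of total cost above $K$, or in defects of the second kind of total cost above $K'-K$.
Delete one point from each violation of (T5).
If $\Sigma>\theta t$, also delete every point involved in defects of the first kind of total cost above $\theta$; there are at most $3\Sigma^2/(\theta^2t)$ such points.
Take $K$ and $K'$ large and then $\delta$ small.
The expected number of points deleted in this paragraph is then at most $\gamma t/2\le\gamma/\eps$.

By \eqref{eq:kept}, there is an outcome in which more than $t-2+N/2000$ points remain.
If $N\le t/2$, take any $t-1$ of them.
At least $t/2-1$ of these are joined to no other, and we redistribute them evenly among the classes.
If $N>t/2$, discard the classes with fewer than $10^{-8}t$ points, and shrink the others to a total of $t-1$ points without going below this size.
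In both cases, the classes are groups satisfying (T1) with $c=10^{-8}$, and no pair allowed by these groups has an arc.
The deletions guarantee (T2)--(T5).
\end{proof}

\subsection{Coloring the first rows}

Given $m$, call the vertices of $[m]$ \emph{early} and the others \emph{late}.
An edge is early or late if both its ends are.
For a partial coloring and an uncolored edge $e$, let $\lambda_e$ be the measure of the colors that would complete a bad triangle on $e$.

\begin{lemma}
\label{lm:rows}
There is an absolute constant $\alpha>0$ such that for every $\sigma>0$ there is $\delta>0$ with the following property.
Let $t$ be large and $m=\lfloor\alpha t\rfloor$, and consider an admissible palette with $h_1\ge1-\delta$.
Then we can color all edges meeting $[m]$ and a set $P$ of late edges, without a bad triangle, so that $\lambda_e\le1/2$ for all uncolored $e$ and every late vertex $j$ satisfies
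\[\deg_P(j)+\sum_{jl\text{ uncolored}}\lambda_{jl}\le\sigma t.\]
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lm:local} with $k=4$, error $1/4$ and an absolute constant $C$ specified below; it gives $\eta$ and $q$.
We choose $\kappa$ small in terms of $q$, then $\alpha$ small in terms of $\kappa$ and $K'$, and then $\theta$ small in terms of these and $\sigma$.
Take a template from Lemma~\ref{lm:template}.
Unless called absolute, implicit constants may depend on $\kappa$, but not on $\alpha$ or $\theta$.
By (T2), there are $O(\theta t)$ witnesses, and $O(1)$ of them belong to each symbol.

Split the late vertices into consecutive intervals $I_1,I_2,\ldots$ with $|I_1|=|G_1|-(m-1)$ and $|I_b|=|G_b|$ for $b>1$.
In each $I_b$, mark $\lfloor|G_b|/20\rfloor$ vertices as \emph{reserved}.
Choose a set $Q\subseteq G_1$ of $\lfloor|G_1|/20\rfloor$ non-special symbols.

\smallskip\noindent\emph{Variables.}
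Each early edge has a variable that picks a symbol from $Q$.
For each early vertex $i$ and each $b$, \emph{row} $i$ has the following variables:
\begin{itemize}
\item each special symbol of $G_b$ picks a reserved vertex of $I_b$;
\item each other symbol of $G_b$ picks $20$ unreserved vertices of $I_b$;
\item each vertex of $I_b$ picks $20$ non-special symbols of $G_b\setminus Q$.
\end{itemize}
All picks are uniform and independent.
A pick on an early edge \emph{proposes} its symbol on that edge.
A pick in row $i$ pairing $x$ with $j$ proposes $x$ on the edge $ij$.
If the symbols of a special pair $(x,y)$ pick $j<l$ respectively in row $i$, then this row proposes their witness on $jl$.
A given symbol can be proposed on a given edge by at most two variables, each with probability $O(1/t)$, where the constant is absolute.

\smallskip\noindent\emph{Forbidden events.}
We forbid five types of events and bound their total probability at a given variable.

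(F1) \emph{In one row and group $G_b$, some $a\le|G_b|/2+1$ variables, all of the second kind or all of the third kind, pick fewer than $a$ distinct values.}
With $g=|G_b|$, each of these variables has between $0.9g$ and $g$ options.
The contribution to condition (a) is at most
\[\sum_{1\le a\le g/2+1}\left(2\Big(\frac{eg}a\Big)^2\Big(\frac a{0.9g}\Big)^{20}\right)^a=o(1).\]
The remaining events use at most six variables each.

(F2) \emph{A symbol is proposed on two adjacent early edges, or on edges $il$ and $i'l$ with $l$ late; or two special symbols in one row pick the same vertex.}
The total is $O(\alpha+\theta)$.

(F3) \emph{A clash $xyz$ is proposed on the left, top and right edge of a triangle; if $z$ is a witness, we require that it come from a different row than $x$ and $y$.}
Such an event has probability $O(t^{-3})$, or $O(t^{-4})$ with a witness.
The variable of a symbol meets $O(t)$ clashes by (T3), each in $O(mt)$ placements, or $O(mt^2)$ with a witness.
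The variable of a vertex meets $O(t^2)$ clashes, each in $O(m)$ placements, or $O(mt)$ with a witness.
The variable of an early edge meets at most $\theta t^2$ clashes, each in $O(t)$ placements.
The total is $O(\alpha+\theta)$.

(F4) \emph{Two rows propose witnesses on the same edge, or propose witnesses that are equal or have $\bar w>\kappa$ on adjacent edges.}
There are at most $m$ choices of the other row.
In the first case there are $O(t)$ pairs of witnesses, each with probability $O(t^{-2})$.
In the second there are $O(1)$ by (T4), each with probability $O(1/t)$.
The total is $O(\alpha)$.

(F5) \emph{A bad triple of distinct witnesses is proposed on a triangle, either by three rows, or by two rows with the two witnesses from the same row belonging to a common symbol.}
By (T4), the first case gives $m^2\cdot O(t)\cdot O(t^{-3})$.
The second gives $m\cdot O(t)\cdot O(t^{-2})$.
The total is $O(\alpha)$.

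Thus (a) holds when $\alpha$ and $\theta$ are small.

\smallskip\noindent\emph{Statistics.}
For late $j<l$, let $X_{jl}$ be the sum of the following terms:
\begin{itemize}
\item $w(x,y)$ whenever $(x,y)$ is allowed and not special, and some row $i$ proposes $x$ on $ij$ and $y$ on $il$;
\item $\bar w(z,z')$ whenever distinct witnesses with $\bar w(z,z')\le\kappa$ are proposed on the other two edges of a triangle containing $jl$, and they come from different rows or belong to a common symbol.
\end{itemize}
By (T2), (T4) and (T5), we have $\EE X_{jl}=O(\theta)+o(1)$.
Consider a single variable and the terms using it, over all $jl$.
Those of the first kind have total expectation bounded by an absolute constant, by (T2).
Those of the second kind have total expectation $O(\alpha)+o(1)$, by (T4) and (T5).
So (b) holds with an absolute constant $C$.

Now fix $q$ variables.
Over all $jl$, at most $C_0q^4$ non-zero terms have all their variables fixed, where $C_0$ is absolute, and each is at most $\kappa$.
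In a term with some but not all variables fixed, an unfixed variable has to hit a prescribed vertex or symbol.
By (T2) and (T4), such terms add $O(1/t)$ to the conditional mean of $X_{jl}$.
The only exception is two witnesses from one row whose common symbol is unfixed, and these terms add $O(t^{-1/2})$ by (T5).
So (c) holds with the bound $1/4$ if $C_0q^4\kappa\le1/8$.

For each late $j$, we use one more statistic.
It is the number of witness proposals on edges at $j$ plus the sum of $X_e$ over the late edges $e$ at $j$, all divided by $\sigma t$.
By the same estimates, its conditional mean is $O(\theta/\sigma)+o(1)\le1/4$, and these statistics add $o(1)$ to (b).
Lemma~\ref{lm:local} gives an outcome that avoids (F1)--(F5) and has all statistics at most $1/2$.

\smallskip\noindent\emph{The coloring.}
Color the early edges as proposed.
For row $i$, place the special symbols as proposed, and set aside the $m-1$ distinct symbols on the early edges at $i$.
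Each $G_b$ now has as many unused symbols as $I_b$ has unused vertices.
Every pick made by an unused symbol or vertex is itself unused.
If Hall's condition failed, it would fail for a set on one side of size at most $|G_b|/2+1$, contrary to (F1).
So the proposals contain a perfect matching, which we use to color the remaining edges at $i$.
Let $P$ be the set of edges with a proposed witness, and color them accordingly.

A triangle with at least two early vertices has three distinct symbols by (F2), and its left and top symbols form an allowed pair.
It is not bad by (F3).
A colored triangle with one early vertex is not bad by (F3) or by the definition of a witness.
A triangle in $P$ is not bad by (F4), (F5) and (T5).
Finally, if $jl$ is uncolored, then no row has a special pair at $j$ and $l$.
Together with (F4) and (T5), this gives $\lambda_{jl}\le X_{jl}$, and the stated bounds follow.
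\end{proof}

\subsection{Completing the coloring}

\begin{lemma}
\label{lm:extremal}
There is $\delta_0\in(0,1/4]$ such that for large $t$ every admissible palette with $h_1\ge1-\delta_0$ has a good coloring of $K_t$.
\end{lemma}

\begin{proof}
Let $\alpha$ be as in Lemma~\ref{lm:rows}, and let $\tau\le1$ be given by Lemma~\ref{lm:extend} for $\delta=\alpha/2$.
Take $\sigma$ small in terms of $\tau$, and let $\delta_0\le1/4$ and a partial coloring be given by Lemma~\ref{lm:rows}.
Let $F$ be the set of uncolored edges with $\lambda_e>\tau/3$.
The graph $F\cup P$ has maximum degree at most $\rho t$, where $\rho=3\sigma/\tau$.

Color each edge of $F$ independently from $\mu$, conditioned on not completing a bad triangle with the existing colors.
These distributions are at most $2\mu$.
Let $\eta$ and $q$ be given by Lemma~\ref{lm:local} for $k=2$ and $\theta=C=1$, and put $\kappa'=\tau/(12q)$.
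Forbid bad triangles in $F\cup P$.
Also forbid adjacent edges of $F\cup P$, not both in $P$, whose colors have $\bar w>\kappa'$.
These events contribute $O(\rho/\kappa')$ to (a).

For each edge $e$ that remains uncolored, consider the triangles containing $e$ whose other two edges are in $F\cup P$ but not both in $P$.
Our statistic is $6/\tau$ times the sum of $\bar w\,\one[\bar w\le\kappa']$ over these pairs of edges.
Given $q$ variables, its mean is at most $O(\rho/\tau)+6q\kappa'/\tau\le1$, and the sums in (b) are $O(\rho/\tau)$.
So for small $\sigma$ we can color $F$ without a bad triangle, increasing each remaining $\lambda_e$ by at most $\tau/3$.

Each uncolored edge is late, so it lies in at most $2\rho t$ triangles with exactly one colored edge.
Hence the second assumption of Lemma~\ref{lm:extend} holds, because $2\tau/3+8\rho\le\tau$.
A late edge shares its smaller end with at most $t-m$ edges going to larger vertices.
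By Lemma~\ref{lm:sym}, it satisfies
\[\sum_fR_{ef}\le h_1(1-m/t)+h_2+h_3\le1-\alpha/2.\]
So the first assumption holds with all rates equal to one, and the coloring extends.
\end{proof}

\section{Main result}
\label{sec:main}

We can now show that $\piu(K_t^{(3)})=(t-3)/(t-2)$ for all large $t$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound is \eqref{eq:rodl}.
For the upper bound, Theorem~\ref{thm:palette} and Lemma~\ref{lm:sym} show that it suffices to find a good coloring for every admissible palette.
Reversing the order of the vertices and of all triples swaps $h_1$ and $h_2$.
By Lemma~\ref{lm:extremal}, we may therefore assume that $h_1,h_2<1-\delta_0$.

Let $h=h_1+h_2+h_3\le1+o(1)$.
Define vectors indexed by the edges of $K_t$ by $g=\one-R\one$ and $r=\one+R\one$.
Then $r-Rr=g+Rg$.
For an edge $ij$ with $i<j$, write $x=i/t$ and $y=j/t$.
Counting adjacent edges gives
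\[g_{ij}=(1-h)+h_1x+h_2(1-y)+h_3(y-x)+o(1).\]
In particular, $g\ge-o(1)$, and all entries of $r$ lie in $[1,3]$.
We bound $g+Rg$ from below, ignoring $o(1)$ terms.

If $h\le1-\delta_0/2$, then $g\ge\delta_0/2$.
Otherwise, some $h_a$ is at least $1/4$.
If $h_1\ge1/4$, we use that $h_2+h_3\ge\delta_0/2$.
Summing over the edges $il$ with $l>i$ gives
\[(g+Rg)_{ij}\ge h_1\Big(x+(h_2+h_3)\frac{(1-x)^2}2\Big)\ge\frac{\delta_0}{16}.\]
The case $h_2\ge1/4$ is symmetric.
If $h_3\ge1/4$, then summing over the edges whose larger end is $i$ or whose smaller end is $j$ gives
\[(g+Rg)_{ij}\ge h_3(y-x)+h_3^2\,\frac{x^2+(1-y)^2}2\ge\frac1{288},\]
since one of $x$, $y-x$ and $1-y$ is at least $1/3$.

In all cases, $(Rr)_e\le r_e-\delta_0/300$ for every edge $e$ when $t$ is large.
Lemma~\ref{lm:extend}, applied with no precolored edges, gives a good coloring.
\end{proof}

\end{document}
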